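\documentclass[a4paper,11pt]{amsart}

\usepackage[margin=1in,includehead,includefoot]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\setlist[enumerate]{label=\textup{(\arabic*)},noitemsep,topsep=3pt,leftmargin=*}
\setlist[itemize]{label=\textbullet,noitemsep,topsep=3pt,leftmargin=1.1em}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\let\leq\leqslant
\let\geq\geqslant
\let\setminus\smallsetminus

\def\valg{\chi_{\mathrm{g}}}
\def\grg{\varGamma_{\mathrm{g}}}

\title{The graph coloring game is not monotone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the coloring game, two players build a proper coloring of a graph from a palette of $k$ colors, one vertex per move; Alice, who starts, wants the coloring to be completed, and Bob wants it to get stuck.
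Zhu asked in 1999 whether a win for Alice with $k$ colors implies a win with $k+1$ colors, or at least with every number of colors that is large enough in terms of $k$.
We answer both questions in the negative: every cofinite subset of $\{4,5,\ldots\}$ is the set of palette sizes for which Alice wins on some bipartite graph.
By the same method, we prove that deciding the winner is PSPACE-complete for every fixed $k\geq 4$, even on bipartite graphs.
Finally, we construct graphs with game chromatic number at most $4$ and arbitrarily large game Grundy number, settling a problem of Havet and Zhu.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Definitions}
All graphs are finite and simple.
The \emph{coloring game} on a graph $G$ with $k$ colors has two players, Alice and Bob, who move alternately, Alice first.
A move gives an uncolored vertex a color from $\{1,\ldots,k\}$ that does not occur on any of its neighbors.
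When no move is left, Alice is the winner if all vertices are colored, and Bob is the winner otherwise.
Let
\[W(G)=\{k\geq 1\colon\text{Alice has a winning strategy on $G$ with $k$ colors}\}.\]
This set contains every integer greater than the maximum degree of $G$, so it is cofinite.
Its least element is the \emph{game chromatic number} $\valg(G)$.

In the \emph{Grundy game}, the players select only the vertices, and each selected vertex receives the least positive integer absent from its neighborhood.
Alice moves first and tries to minimize the number of colors used, and Bob tries to maximize it.
The outcome under optimal play is the \emph{game Grundy number} $\grg(G)$.

\subsection*{History}
The coloring game goes back to Brams (see \cite{Gar81}) and Bodlaender \cite{Bod91}.
Much of the work on it concerns special classes of graphs.
For instance, $\valg(G)\leq 4$ for forests \cite{FKKT93} and $\valg(G)\leq 17$ for planar graphs \cite{Zhu08}; see \cite{BGKZ07} for a survey.
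The strategies behind these two bounds remain winning when the palette is enlarged.
Zhu \cite{Zhu99} asked whether this reflects a general fact:
\begin{enumerate}[label=\textup{(Q\arabic*)}]
\item\label{q:one} Does $k\in W(G)$ imply $k+1\in W(G)$?
\item\label{q:two} Is there a function $f$ such that $k\in W(G)$ implies $\ell\in W(G)$ for all $\ell\geq f(k)$?
\end{enumerate}
The problem has remained open; see \cite{CNSS26,Hol24} for recent accounts.
It has been settled for several modified games.
Charpentier, Hocquard, Sopena, and Zhu \cite{CHSZ20} showed that both answers are negative if the colored vertices must induce a connected subgraph.
Hollom \cite{Hol24} showed the same for the game in which the vertices must be colored in a prescribed order, and he proved that the arboricity game is monotone.

Bodlaender \cite{Bod91} asked about the complexity of the coloring game.
Costa, Pessoa, Sampaio, and Soares \cite{CPSS20} proved that it is PSPACE-complete, and Marcilon, Martins, and Sampaio \cite{MMS20} extended this to several variants.
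In these results the number of colors is part of the input.
The complexity for a fixed number of colors has been open \cite{CNSS26}.

Havet and Zhu \cite{HZ13}, who defined the Grundy game, posed two problems comparing it with the coloring game.
The first, whether $\valg(G)$ is bounded by a function of $\grg(G)$, was answered negatively by Krawczyk and Walczak \cite{KW15} in their study of games on incomparability graphs.
The second asks whether $\grg(G)\leq\valg(G)$ for all $G$; it is repeated as an open problem in \cite{Hol24,MMS20}.

\subsection*{Results}
Our main result is that from four colors on, the winner can depend on the number of colors in an arbitrary way, subject only to Alice winning eventually.

\begin{thm}
\label{thm:main}
For every cofinite set\/ $W\subseteq\{4,5,\ldots\}$, there is a connected bipartite graph\/ $G$ with\/ $W(G)=W$.
\end{thm}

\noindent
In particular, for every $N\geq 5$ there is a graph on which Alice wins with $4$ colors and loses with each of $5,\ldots,N$ colors.
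Hence the answer to both \ref{q:one} and \ref{q:two} is no.
The construction is explicit, and it gives a counterexample to \ref{q:one} with $286$ vertices.
The number $4$ is within one of best possible, by the following simple observation.

\begin{prop}
\label{prop:two}
If\/ $\valg(G)\leq 2$, then\/ $W(G)$ contains every\/ $k\geq\valg(G)$.
\end{prop}

The idea behind Theorem \ref{thm:main} is to leave Bob a single line of attack, in which each of his moves is a threat.
Alice has to answer the threats, but her answers let her place colors of her choice next to one special vertex.
Bob's decisive move is at that vertex.
If the palette is small, Alice has by then forbidden there every color that would be of use to him.
That a small palette gives Alice more control over Bob's options is also the principle of Hollom's example for the ordered game \cite{Hol24}.
Our task is to make the graph itself enforce the order of play, for all palette sizes at once.
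The same mechanism can simulate quantified formulas without any additional colors.

\begin{thm}
\label{thm:pspace}
For every fixed\/ $k\geq 4$, it is PSPACE-complete to decide whether\/ $k\in W(G)$, and it is PSPACE-complete to decide whether\/ $\valg(G)\leq k$, even if\/ $G$ is connected and bipartite.
\end{thm}

\noindent
For $k=3$, we settle neither \ref{q:one} nor the complexity of the game.

Our last result solves the second problem of Havet and Zhu.
Together with the result of \cite{KW15}, it shows that neither of $\valg$ and $\grg$ is bounded by a function of the other.

\begin{thm}
\label{thm:grundy}
For every\/ $n$, there is a bipartite graph\/ $G$ with\/ $\valg(G)\leq 4$ and\/ $\grg(G)\geq n$.
\end{thm}

\section{Gadgets and traps}
\label{sec:tools}

Suppose the game is played with $k$ colors, and let $N(v)$ denote the set of neighbors of a vertex $v$.
A \emph{position} is a proper coloring of some of the vertices, and an \emph{extension} of it is a position obtained by coloring zero or more further vertices.
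A vertex \emph{sees} the colors of its neighbors, and it is \emph{blocked} if it sees all $k$ colors.
Bob wins exactly when some vertex gets blocked.
A vertex is \emph{safe} in a position if it is not blocked in any extension.
Colored vertices and vertices of degree less than $k$ are safe.
We will often use one more criterion:
\begin{enumerate}[label=\textup{($*$)}]
\item\label{safe} If a vertex $g$ has color $c$ and all vertices in $N(v)\setminus N(g)$ are colored with colors other than $c$, then $v$ will never see $c$, so $v$ is safe.
\end{enumerate}
A position is \emph{secured} by an independent set $D$ if
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item\label{s:block} every extension that has a blocked vertex has a blocked vertex in $D$,
\item\label{s:two} every uncolored vertex of $D$ sees at most two colors,
\item\label{s:apart} no two vertices of $D$ have a common uncolored neighbor.
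\end{enumerate}
For example, a position in which all vertices are safe is secured by the empty set.

\begin{lem}
\label{lem:secured}
If\/ $k\geq 4$, then Alice wins from every secured position, whoever moves next, even if Bob is allowed to pass.
\end{lem}

\begin{proof}
As Bob may pass, we can assume that it is his turn.
By \ref{s:two} and \ref{s:apart}, after his move at most one uncolored vertex of $D$ sees three colors, and none sees more.
By \ref{s:block}, no vertex is blocked.
Alice colors an uncolored vertex of $D$ that sees the most colors or, if all of $D$ is colored, any remaining vertex.
Since $D$ is independent, the new position is again secured by $D$.
\end{proof}

A \emph{gadget} is a connected bipartite graph with sides $A$ and $B$ and with a \emph{root} $r\in A$ such that $N(r)=B$.
The \emph{auxiliary game} on a gadget is the coloring game in which $r$ has color $1$ from the outset and Bob moves first.
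In this game every vertex of $B$ sees color $1$, and every vertex of $A$ is safe by \ref{safe}.
We call the gadget
\begin{itemize}
\item \emph{$k$-defensible} if Alice wins the auxiliary game with $k$ colors even if Bob is allowed to pass,
\item \emph{$k$-vulnerable} if Bob wins the auxiliary game with $k$ colors even if Alice is allowed to pass.
\end{itemize}
As in \cite{KW15}, we get from an auxiliary game to the ordinary one by taking several copies.

\begin{lem}
\label{lem:glue}
Let\/ $k\geq 2$, let\/ $\mathcal{H}$ be a non-empty finite family of gadgets, and let\/ $G$ be the connected bipartite graph obtained by taking three copies of each member of\/ $\mathcal{H}$ and identifying all the roots.
If every member of\/ $\mathcal{H}$ is\/ $k$-defensible, then\/ $k\in W(G)$.
If some member of\/ $\mathcal{H}$ is\/ $k$-vulnerable, then\/ $k\notin W(G)$.
\end{lem}

\begin{proof}
Once the root is colored, a move in one copy has no effect on the other copies.
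In the first case, Alice colors the root with $1$ and then answers each move of Bob in the copy where it was made.
If that copy is already fully colored, she moves in an unfinished copy as if Bob had passed there.
No vertex ever gets blocked.

In the second case, Bob colors the root in his first move unless Alice has done so.
Thus at his first or second turn the root is colored, say with $1$, and at most two other vertices are colored.
In some copy of the vulnerable gadget only the root is colored.
Bob follows his winning strategy in that copy, treating Alice's moves elsewhere as passes.
\end{proof}

Let $d\geq 1$, $U\subseteq B$, and $r\in Y\subseteq A$.
A \emph{trap} of \emph{depth} $d$ with the set of \emph{guards} $U$ and the set of \emph{anchors} $Y$ consists of the following new vertices:
\begin{itemize}
\item a \emph{node} $s_\sigma$, added to $A$, for every non-empty binary word $\sigma$ of length at most $d$,
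\item a \emph{target} $t_\tau$, added to $B$, for every binary word $\tau$ of length $d$.
\end{itemize}
We join $s_\sigma$ to $t_\tau$ whenever $\sigma$ is a prefix of $\tau$ (possibly $\sigma=\tau$), every node to every guard, and every target to every anchor.
The guards and the anchors do not count as vertices of the trap, and in our gadgets they never belong to any trap.
A trap is \emph{untouched} if all its vertices are uncolored.
It is \emph{open} if it is untouched, all its guards and anchors are colored, and every color that occurs on a guard also occurs on an anchor.

In the next proof Bob keeps a shrinking set of uncolored vertices that see more and more colors, much as he does in the lower bounds of \cite{KW15}.

\begin{lem}
\label{lem:trap}
If a trap of depth\/ $d$ is open and its anchors carry at least\/ $k-d$ distinct colors, then Bob wins, whoever moves next, even if Alice is allowed to pass.
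\end{lem}

\begin{proof}
The \emph{branch} of a word $\sigma$ is the set of nodes and targets whose index has prefix $\sigma$.
Bob starts with the empty word $\sigma$.
At his turn, Alice has touched at most one of the branches of $\sigma0$ and $\sigma1$.
He replaces $\sigma$ by one of these two words whose branch is uncolored, and he gives $s_\sigma$ a color that occurs neither on the anchors nor on the nodes he has chosen before.
This is legal, because the only colored neighbors of $s_\sigma$ are guards.
After at most $d$ steps, all $k$ colors occur on the anchors and the chosen nodes, and then the targets in the branch of $\sigma$ are blocked.
\end{proof}

\section{Prescribing the winner}
\label{sec:main}

For every $m\geq 4$ we construct a gadget $H_m$ on which Bob wins with $m$ colors and loses with any other number $k\geq 4$ of colors.
Let $n=m-3$.
We start with the vertices
\[r,y,z\in A\qquad\text{and}\qquad x_1,\ldots,x_n,\ w_0,w_1,\ldots,w_n,\ u_1,u_2\in B.\]
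We join $r$ to all of $B$, we join $y$ to $u_1$ and $u_2$, and we join $z$ to $x_1,\ldots,x_n$ and $w_1,\ldots,w_n$ (but not to $w_0$).
Then we add the following traps; the only guard of $P_0$ is $w_0$.
\[
\begin{array}{l|c|l|l}
\text{trap}&\text{depth}&\text{guards}&\text{anchors}\\\hline
P_i\quad(0\leq i\leq n)&m-2&x_1,\ldots,x_i,w_i&r,y\\
Q_j\quad(j=1,2)&m-3&x_1,\ldots,x_n,u_j&r,y,z
\end{array}
\]
Thus $N(x_i)$ consists of $r$, $z$, and the nodes of $P_i,\ldots,P_n,Q_1,Q_2$.

\begin{lem}
\label{lem:bob}
The gadget\/ $H_m$ is\/ $m$-vulnerable.
\end{lem}

\begin{proof}
Bob colors $y$ with $2$.
If Alice does not answer in $P_0\cup\{w_0\}$, then $w_0$ still sees only color $1$.
In that case Bob colors $w_0$ with $2$, which opens $P_0$, and he wins by Lemma \ref{lem:trap}.
So assume that she answers in $P_0\cup\{w_0\}$.

Next, for $i=1,\ldots,n$, Bob colors $x_i$ with $2$.
Assume inductively that Alice's earlier moves were all in the sets $P_h\cup\{w_h\}$ with $h<i$.
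Then $x_i$ sees only color $1$, so Bob's move is legal.
Since $N(w_i)\subseteq N(x_i)$, the vertex $w_i$ will never see color $2$.
Hence, if Alice does not answer in $P_i\cup\{w_i\}$, Bob colors $w_i$ with $2$, opens $P_i$, and wins.
So again we can assume that she does.

After these rounds, $z$ is uncolored and its colored neighbors are among $x_1,\ldots,x_n,w_1,\ldots,w_n$.
Therefore it sees at most $n$ of the $n+1$ colors $3,\ldots,m$, and Bob can give it a color $c\geq 3$.
For some $j\in\{1,2\}$, Alice's answer is not in $Q_j\cup\{u_j\}$.
Then $u_j$ sees only the colors $1$ and $2$, and Bob colors it with $c$.
The guards of $Q_j$ now carry the colors $2,c$, and its anchors carry the colors $1,2,c$.
So $Q_j$ is open, and Bob wins by Lemma \ref{lem:trap}.
\end{proof}

\begin{lem}
\label{lem:alice}
The gadget\/ $H_m$ is\/ $k$-defensible for every\/ $k\geq 4$ with\/ $k\neq m$.
\end{lem}

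\begin{proof}
For $1\leq i\leq n$, let $B_i$ consist of $x_i,\ldots,x_n$, $w_i,\ldots,w_n$, $u_1,u_2$, and the targets of $P_i,\ldots,P_n,Q_1,Q_2$.
Thus $B$ consists of $B_1$, the vertex $w_0$, and the targets of $P_0$.
By construction,
\begin{align}
N(v)&\subseteq N(w_i)\cup\{y\}&&\text{for every target $v$ of $P_i$}&&(0\leq i\leq n),\label{eq:w}\\
N(v)&\subseteq N(x_i)\cup\{y\}&&\text{for every $v\in B_i$}&&(1\leq i\leq n).\label{eq:x}
\end{align}

Suppose first that Bob does not begin by giving $y$ a color other than $1$.
Then Alice colors $y$ with $1$, unless Bob has done so.
Now $y$ has the same color as $r$.
By \eqref{eq:w} and \eqref{eq:x}, in every extension, each target of $P_0$ sees only colors seen by $w_0$, and each vertex of $B_1$ sees only colors seen by $x_1$.
The vertices $w_0$ and $x_1$ see at most two colors each, and their only common neighbor is $r$.
So the position is secured by $\{w_0,x_1\}$, and Alice wins by Lemma \ref{lem:secured}.

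By the symmetry of the colors $2,\ldots,k$, we can now assume that Bob begins by coloring $y$ with $2$.
Alice colors $w_0$ with $3$.
As long as Bob colors $x_1,x_2,\ldots$ in this order with color $2$, she answers his move at $x_i$ by giving $w_i$ the color $\min\{i+2,k\}$.
This is legal, as $w_i$ sees only color $1$ at that time.
Once $w_i$ is colored, the targets of $P_i$ are safe by \eqref{eq:w} and \ref{safe}.

Suppose that Bob departs from this sequence when he is due to color $x_i$.
If he leaves $x_i$ uncolored, then $x_i$ sees at most two colors, and since $k\geq 4$, Alice can give it a color other than $2$.
Otherwise he has given $x_i$ such a color himself.
In both cases all vertices of $B_i$ become safe by \eqref{eq:x} and \ref{safe}.
The other vertices are safe already, so Alice wins.

It remains to consider the position after Alice's move at $w_n$.
We claim that it is secured by $\{u_1,u_2\}$.
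These two vertices see only the colors $1$ and $2$, and their common neighbors $r$ and $y$ are colored.
Every other vertex is safe, except possibly the targets of $Q_1$ and $Q_2$.
Let $t$ be a target of $Q_j$.
If $k>m$, then $t$ is safe, because it has degree $m$.
If $k<m$, then $k\leq n+2$, so $z$ sees all of the colors $2,\ldots,k$ on $x_1,w_1,\ldots,w_n$ and can only receive color $1$.
Since $N(t)\subseteq N(u_j)\cup\{z\}$, in every extension $t$ sees only colors seen by $u_j$.
This proves the claim, and Alice wins by Lemma \ref{lem:secured}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $H_3$ consist of the root $r$ and one trap of depth $2$ with anchor $r$ and no guards.
By Lemma \ref{lem:trap}, it is $2$-vulnerable and $3$-vulnerable.
It is $k$-defensible for every $k\geq 4$, because its targets have degree $3$.
Let $G$ be the graph of Lemma \ref{lem:glue} for the finite family $\mathcal{H}=\{H_m\colon m\geq 3,\ m\notin W\}$.
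If $k\in W$, then every member of $\mathcal{H}$ is $k$-defensible, by the above and Lemma \ref{lem:alice}.
If $k\geq 2$ and $k\notin W$, then some member is $k$-vulnerable, by the above and Lemma \ref{lem:bob}.
Finally, $1\notin W(G)$, as $G$ has an edge.
Hence $W(G)=W$.
\end{proof}

The gadget $H_5$ has $9+3\cdot 22+2\cdot 10=95$ vertices besides the root.
So Lemma \ref{lem:glue} with $\mathcal{H}=\{H_5\}$ gives a graph with $286$ vertices on which Alice wins with $4$ colors and loses with $5$.

\begin{proof}[Proof of Proposition \ref{prop:two}]
If $1\in W(G)$, then $G$ has no edges.
So let Alice have a winning strategy $\Sigma$ with two colors; in particular, $G$ is bipartite.
After each of her moves according to $\Sigma$, every component that has a colored vertex is dominated by its colored vertices.
Indeed, otherwise there is a path $v_0v_1v_2$ such that $v_0$ is colored and $v_2$ is uncolored and sees no color, and Bob blocks $v_1$ by coloring $v_2$.
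Hence the first colored vertex $v$ of a component either dominates that component alone, or is colored by Bob and dominates it together with Alice's immediate answer $v'$.

With $k\geq 3$ colors, Alice imagines a game with two colors in which the same vertices are colored in the same order, and she chooses her vertices according to $\Sigma$.
Bob's moves can be copied to the imagined game with some color, because no vertex gets blocked there.
In the real game she uses any legal colors, except that each answer $v'$ gets a color different from that of $v$.
As soon as $v$, or $v$ and $v'$, dominate their component, all its vertices are safe in the real game.
If $v$ and $v'$ lie on opposite sides, this follows from \ref{safe}.
In the other cases, all uncolored vertices of the component have degree at most $2$.
\end{proof}

\section{Hardness for a fixed number of colors}
\label{sec:pspace}

Fix $k\geq 4$.
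Deciding whether a fully quantified Boolean formula $\Phi=\mathsf{Q}_1v_1\ldots\mathsf{Q}_nv_n\,\varphi$ is true is PSPACE-complete for $\varphi$ in conjunctive normal form \cite{Sto76}.
By negation, the same holds for $\varphi$ in disjunctive normal form, and this is the version we use.
We assume that $n\geq 1$ and that no term of $\varphi$ contains both a literal $p$ and its negation $\bar p$.
Bob will set the existential variables and Alice the universal ones.
They are made to do so in order by a sequence of threats, as is usual in reductions for positional games; see \cite{Sch78}.

To construct the gadget $H_\Phi$, we start with $r,y\in A$ and with the following vertices of $B$, all joined to $r$: the vertices $w_0,x_0',w_0'$ and, for $1\leq i\leq n$, the vertices $x_i,w_i,x_i',w_i'$ and the literals $v_i,\bar v_i$.
We refer to all these vertices of $B$ as guards.
For $0\leq i\leq n$, let $X_i=\{x_0',x_1,x_1',\ldots,x_i,x_i'\}$.
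We add the following traps, each of depth $k-2$ and with anchors $r,y$:
\begin{itemize}
\item two \emph{initial traps}, with guard sets $\{w_0\}$ and $\{x_0',w_0'\}$;
\item for $1\leq i\leq n$, a trap $C_i$ with guard set $X_{i-1}\cup\{v_i,\bar v_i\}$ if $v_i$ is existential, and with guard set $X_{i-1}\cup\{x_i,v_i,\bar v_i\}$ if $v_i$ is universal;
\item for $1\leq i\leq n$ and $p\in\{v_i,\bar v_i\}$, a trap $P(p)$ with guard set $X_{i-1}\cup\{x_i,p,w_i\}$ and a trap $P'(p)$ with guard set $X_i\cup\{p,w_i'\}$;
\item for every term of $\varphi$, a \emph{term trap} whose guards are $X_n$ and the literals of the term.
\end{itemize}
The five traps $C_i,P(v_i),P(\bar v_i),P'(v_i),P'(\bar v_i)$ form \emph{stage} $i$.
Observe that
\begin{align}
N(g)&\subseteq N(x_0')&&\text{for every guard $g\neq w_0$},\label{eq:guard}\\
N(t)&\subseteq N(g)\cup\{y\}&&\text{for every target $t$ and every guard $g$ of the same trap}.\label{eq:target}
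\end{align}
To \emph{take} a vertex means to color it with $2$, and to \emph{spoil} a guard means to give it any other color.

\begin{lem}
\label{lem:true}
If\/ $\Phi$ is true, then\/ $H_\Phi$ is\/ $\ell$-vulnerable for\/ $2\leq\ell\leq k$.
\end{lem}

\begin{proof}
Bob first takes $y$.
By Lemma \ref{lem:trap}, he now wins as soon as all guards of an untouched trap are taken.
Call an untouched trap a \emph{threat} if one of its guards is uncolored and the others are taken.
The trap guarded by $w_0$ is a threat, so Alice must color $w_0$ or a vertex of that trap.
Then Bob takes $x_0'$.
By \eqref{eq:guard}, from now on he can take any uncolored guard other than $w_0$.
We can therefore assume that Alice meets every threat at once, by coloring its last guard or one of its vertices.
In particular, she does so for the second initial trap.

Bob now goes through the stages $i=1,\ldots,n$.
In stage $i$ he takes $x_i$, $x_i'$, and one literal $p\in\{v_i,\bar v_i\}$, which he declares true.
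Alice's answers will be confined to the traps of stage $i$ and the vertices $\bar p,w_i,w_i'$, so they affect neither the later stages nor the vertices of the term traps.

If $v_i$ is existential, Bob chooses $p$ according to a strategy witnessing that $\Phi$ is true.
He takes $p$, $x_i$, and $x_i'$ in this order, creating in turn the threats $C_i$, $P(p)$, and $P'(p)$.

If $v_i$ is universal, Bob first takes $x_i$.
The sets of uncolored guards of $C_i$, $P(v_i)$, and $P(\bar v_i)$ are now the three two-element subsets of $\{v_i,\bar v_i,w_i\}$.
Suppose that Alice colors none of $v_i,\bar v_i,w_i$.
Then two of these three traps are still untouched.
Bob takes their common uncolored guard, creating two threats with different last guards, and he wins.
So Alice colors one of $v_i,\bar v_i,w_i$.
If she colors a literal, Bob takes the other literal $p$, creating the threat $P(p)$.
If she colors $w_i$, he takes $p=v_i$, creating the threat $C_i$.
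After her answer he takes $x_i'$, creating the threat $P'(p)$.

The literals taken by Bob satisfy some term of $\varphi$.
When he takes $x_n'$, the trap of that term becomes open, and he wins.
\end{proof}

\begin{lem}
\label{lem:false}
If\/ $\Phi$ is false, then\/ $H_\Phi$ is\/ $k$-defensible.
\end{lem}

\begin{proof}
Suppose that Bob does not begin by giving $y$ a color other than $1$.
Then Alice makes sure that $y$ has color $1$.
By \eqref{eq:guard} and \eqref{eq:target}, the position is secured by $\{w_0,x_0'\}$, just as in the proof of Lemma \ref{lem:alice}.
So we can assume that Bob begins by taking $y$.

Call a trap \emph{dead} if one of its guards is spoiled, and \emph{live} otherwise.
By \eqref{eq:target} and \ref{safe}, the targets of a dead trap are safe.
Since $k\geq 4$, Alice can spoil any uncolored guard that sees at most two colors.
She starts by spoiling $w_0$.
If Bob does not take $x_0'$ next, then she spoils it, unless he has done so, and all vertices are safe by \eqref{eq:guard}, \eqref{eq:target}, and \ref{safe}.
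So assume that he takes $x_0'$, and let Alice spoil $w_0'$.
Now both initial traps are dead, and all guards are safe by \eqref{eq:guard} and \ref{safe}.
It suffices for Alice to reach a position in which all traps are dead.

At Bob's turn, let the \emph{front} be the first uncolored vertex in the sequence $x_1,x_1',\ldots,x_n,x_n'$.
Call a live trap \emph{pending} if the front is not one of its guards.
Call a move of Bob \emph{regular} if he takes the front, takes a guard of a pending trap, or colors a vertex of a pending trap.
As long as his moves are regular and the front exists, Alice will keep the following invariant at his turns:
\begin{enumerate}[label=\textup{($**$)}]
\item\label{inv} The front sees only color $1$, and there is at most one pending trap.
If there is one, then it has exactly two uncolored guards, they see only color $1$, and no other trap has both of them as guards.
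\end{enumerate}

We first show that if \ref{inv} holds and Bob passes or makes a move that is not regular, then Alice wins.
Let $f$ be the front.
If there is no pending trap, she spoils $f$, unless Bob has done so, and all traps are dead.
Otherwise, let $g$ and $h$ be the uncolored guards of the pending trap.
If Bob has spoiled $f$, she spoils $g$, and if he has spoiled $g$ or $h$, she spoils $f$; again all traps are dead.
In the remaining case, $f$, $g$, and $h$ are still uncolored, and Bob has not colored a common neighbor of $g$ and $h$.
So we can assume that $g$ sees only color $1$, while $f$ and $h$ see at most two colors each.
Alice spoils $f$, which leaves only the pending trap live.
Suppose that it is still live after Bob's next turn.
If he has taken $g$, she spoils $h$, and otherwise she spoils $g$.
Then all traps are dead.

We now describe her answers to regular moves.
When stage $i$ begins, all of $X_{i-1}$ is taken and all traps of earlier stages are dead.
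The guards with index at least $i$ are uncolored, and the traps of stages $i,\ldots,n$ and the term traps are untouched.
Thus the front is $x_i$.
If $v_i$ is existential, then $C_i$ is the only pending trap, and if $v_i$ is universal, then no trap is pending.
The stage follows one of the rows below, for some $p\in\{v_i,\bar v_i\}$.
In Bob's columns, a guard means that he takes it, and a trap means that he colors one of its vertices.
Alice always spoils the guard shown.
\[
\begin{array}{cc|cc|cc}
\text{Bob}&\text{Alice}&\text{Bob}&\text{Alice}&\text{Bob}&\text{Alice}\\\hline
p\text{ or }C_i&\bar p&x_i&w_i&x_i'&w_i'\\
x_i&\bar p&p\text{ or }P(p)&w_i&x_i'&w_i'\\
x_i&\bar p&w_i&p&x_i'&w_i'\\
x_i&\bar p&x_i'&p&&
\end{array}
\]
The first row occurs only if $v_i$ is existential.
Unless Bob starts the stage by taking a literal, Alice is free to choose $p$.

After Alice's first move in the first row, no trap is pending and the front is $x_i$.
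After her first move in the other rows, the front is $x_i'$ and the only pending trap is $P(p)$, with uncolored guards $p$ and $w_i$.
After her second move in the first three rows, no trap is pending and the front is $x_i'$.
So the table covers all regular moves.
In each row Bob colors at most one vertex of a trap.
Alice kills that trap at once, and neither the front nor any later vertex of the sequence $x_1,x_1',\ldots,x_n,x_n'$ is among its guards.
It follows that \ref{inv} is preserved and that every guard spoiled by Alice sees at most two colors, so her moves are legal.
At the end of each row, $X_i$ is taken and all five traps of stage $i$ are dead, as required for the next stage.

Alice declares $p$ true.
For universal $v_i$, she chooses $p$ according to a strategy witnessing that $\Phi$ is false.
After stage $n$, every term of $\varphi$ contains a false literal, and she has spoiled every false literal.
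Hence the term traps are dead as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pspace}]
Both problems are in PSPACE, because the game lasts at most $|V(G)|$ moves.
Given $\Phi$, let $G$ be the graph of Lemma \ref{lem:glue} for $\mathcal{H}=\{H_\Phi\}$.
As $k$ is fixed, every trap has constant size, and $G$ can be constructed in polynomial time.
If $\Phi$ is false, then $k\in W(G)$ by Lemma \ref{lem:false}, so $\valg(G)\leq k$.
If $\Phi$ is true, then $W(G)$ contains none of $1,\ldots,k$, by Lemma \ref{lem:true} and because $G$ has an edge.
Since PSPACE is closed under complement, both problems are PSPACE-hard.
\end{proof}

\section{The Grundy game}
\label{sec:grundy}

Let $n\geq 2$.
Let $Z$ be the graph with vertices $a_1,\ldots,a_n,b_1,\ldots,b_n$ and edges $a_ib_j$ for $i\neq j$, together with two leaves $e_1,e_2$ attached to $a_1$ and one leaf $e_3$ attached to $b_1$.
The word \emph{leaf} will refer only to $e_1,e_2,e_3$.
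We call $a_i$ and $b_i$ \emph{mates}.
Without the leaves, this is the well-known example on which Bob forces $n$ colors by copying each move of Alice to the mate; see \cite{DZ99}.
The leaves break the symmetry in a way that Alice can exploit only if she is free to choose colors.

\begin{lem}
\label{lem:Z}
Alice wins the coloring game on\/ $Z$ with\/ $4$ colors when Bob starts and is allowed to pass.
\end{lem}

\begin{proof}
Let $\pi_0$ be the empty position, let $\pi_1$ be the position in which only $e_1$ is colored, with color $1$, and let $\pi_2$ be the position in which only $e_1,e_2,e_3$ are colored, with colors $1,2,1$, respectively.
If Bob passes in $\pi_0$, Alice moves to $\pi_1$.
If he colors $e_3$ with $1$ in $\pi_1$, she moves to $\pi_2$.
We show that after any other turn of Bob in $\pi_0$, $\pi_1$, or $\pi_2$, she can move to a secured position, so that Lemma \ref{lem:secured} applies.
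The leaves are always safe.

\emph{Case 1}: Bob passes or colors a leaf.
Then one of $a_1,b_1$, call it $g$, sees a color $c$ that its mate $h$ does not see.
Alice colors $h$ with $c$.
Say $g=a_1$; the argument for $g=b_1$ is the same.
All of $a_1,\ldots,a_n$ see $c$, so $b_2,\ldots,b_n$ will never see $c$ and are safe.
In every extension, $a_2,\ldots,a_n$ see only colors seen by $a_1$.
Since $g$ sees at most two colors, the position is secured by $\{g\}$.

\emph{Case 2}: Bob colors $a_i$ or $b_i$.
Alice gives its mate a different color, which is possible because the mate sees at most two colors.
By \ref{safe}, all $a_j$ and $b_j$ with $j\neq 1$ become safe, so we are done if $i=1$.
Let $i\neq 1$.
The vertices $a_1$ and $b_1$ are non-adjacent and have no common neighbor, and $b_1$ sees at most two colors.
So it suffices that $a_1$ sees at most two colors or is safe.
If Bob has colored $a_i$, Alice uses color $1$ or $2$ on $b_i$, and then $a_1$ sees at most two colors.
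If he has colored $b_i$, she uses color $3$ or $4$ on $a_i$.
Then $a_1$ sees at most two colors if Bob moved from $\pi_0$ or $\pi_1$, and it is safe by \ref{safe} if he moved from $\pi_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:grundy}]
Let $G$ be the disjoint union of two copies of $Z$.
With $4$ colors, Alice answers Bob in the copy where he has moved, using Lemma \ref{lem:Z}.
In her first move, and whenever that copy is fully colored, she plays in an unfinished copy as if Bob had passed there.
Hence $\valg(G)\leq 4$.

In the Grundy game, Bob answers each vertex with its mate until Alice first selects a leaf.
Let $Z_1$ be the copy containing that leaf.
Bob answers with a leaf of $Z_1$ so that both $a_1$ and $b_1$ have a colored leaf.
Call the third leaf of $Z_1$ and the uncolored vertices of the other copy \emph{spare}.
The other copy has $2n+3$ vertices, of which an even number are colored, so the number of spare vertices is even.
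From now on, Bob answers a spare vertex with a spare vertex and any other vertex with its mate.

We claim that mates in $Z_1$ receive equal colors.
Suppose that Alice selects $a_i$ or $b_i$ in $Z_1$ and that the claim holds for the pairs selected earlier.
Those pairs show the same colors to $a_i$ and $b_i$.
If $i=1$, then all leaves of $Z_1$ selected so far have color $1$, and either both or neither of $a_1,b_1$ has such a leaf.
Thus $a_i$ and $b_i$ see the same colors.
They are non-adjacent and are selected consecutively, so they receive the same color, as claimed.
Since $a_i$ is adjacent to $b_j$ for $i\neq j$, the $n$ pairs receive $n$ distinct colors.
Hence $\grg(G)\geq n$.
\end{proof}

\end{document}
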